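# The Failure of Logarithmic Oracle Inequalities for Arbitrary Estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Gaussian regression with $n$ fixed design points, $K$ deterministic functions or $K$ affine estimators can be aggregated at the price $\sigma^2(\log K)/n$. This paper shows that no comparable bound holds for general estimators, whatever the aggregation method and whatever the leading constant. For $K=n$, the price is at least $e^{c\sqrt{\log n}}\sigma^2/n$. For exponentially many estimators, it can exceed any fixed power of $\log K$ by a power of $n$. The same bounds apply to minimax adaptation over $K$ classes under squared loss. When the estimators are instead evaluated at the inflated noise variance $(1+\delta)\sigma^2$, as in sample splitting, we identify the optimal rate of aggregation, $\sigma^2(\log K)/(n\delta)$, for large families and in a range of $\delta$ that extends below every power of $1/\log n$. The proofs rest on a recursive construction of binary codes whose posterior entropy falls abruptly with the signal-to-noise ratio but has small fluctuations.

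## 1. Introduction

Aggregation is a general route to adaptive estimation: one builds an estimator for each model and then combines them at a small extra cost. This paper asks whether the second step is always possible.

We work in the setting of Rigollet and Tsybakov (2012). One observes
$$Y_i=\eta(x_i)+\xi_i,\qquad i=1,\dots,n, \tag{1.1}$$
where the $x_i$ are distinct deterministic points and the $\xi_i$ are independent $\mathcal N(0,\sigma^2)$ variables, with $\sigma$ known. Functions are identified with vectors in $\mathbb R^n$. The loss of an estimator $\hat f$ is
$$R(\hat f)=\frac1n\sum_{i=1}^n[\hat f(x_i)-\eta(x_i)]^2 .$$
Given estimators $\hat f_1,\dots,\hat f_K$, the aggregation problem is to find an estimator $\tilde f$ such that, for all $\eta$,
$$\mathbb E R(\tilde f)\le C\min_{1\le j\le K}\mathbb E R(\hat f_j)+\Delta . \tag{1.2}$$
We allow $\tilde f$ to be any function of the data. It need not be a combination of the $\hat f_j$ or be efficiently computable.

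For deterministic $\hat f_j$, inequality (1.2) holds with $C=1$ and $\Delta$ of order $\sigma^2(\log K)/n$, which is the optimal rate (Tsybakov, 2003). Leung and Barron (2006) obtained the same bound for projection estimators computed from the data (1.1). Their result is the basis of the sparsity pattern aggregation of Rigollet and Tsybakov (2012), where the number of estimators is exponentially large. The theory was extended to affine estimators by Dalalyan and Salmon (2012), Dai et al. (2014), Bellec (2018) and Peng (2026).

Results for nonlinear estimators involve additional structure. Bellec and Zhang (2021) assume a Lipschitz condition. The bounds of Baraud, Giraud and Huet (2014) depend on how well the estimators are approximated by linear spaces. The general alternative is sample splitting (Nemirovski, 2000; Goldenshluger, 2009), which compares $\tilde f$ with the $\hat f_j$ run on noisier data.

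Inequality (1.2) is closely tied to adaptation. Let $\mathcal R(\mathcal F)=\inf_{\hat f}\sup_{\eta\in\mathcal F}\mathbb E R(\hat f)$ be the minimax risk over a class $\mathcal F$. Applied to minimax estimators, (1.2) gives
$$\mathcal R\Big(\bigcup_{j=1}^K\mathcal F_j\Big)\le C\max_{1\le j\le K}\mathcal R(\mathcal F_j)+\Delta . \tag{1.3}$$

One may hope that (1.2), or at least (1.3), holds in general at the expense of a larger constant $C$ and some logarithmic factors in $\Delta$. We show that this is false. We also show that the remainder term obtained by sample splitting is of optimal order, even when the held-out fraction of the data is very small. Without splitting, our results are lower bounds only, and the exact order of the best remainder remains open.

Section 2 recalls sample splitting and gives a first counterexample. Section 3 states the main results. Section 4 describes the construction, and Section 5 discusses related problems. The longer proofs are in the Appendix.

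## 2. Aggregation by Sample Splitting

### 2.1 The Price of Splitting

Write $\mathbb E_\delta$ for the expectation in model (1.1) with noise variance $(1+\delta)\sigma^2$, so that $\mathbb E=\mathbb E_0$. The next bound combines two known tools.

**Proposition 2.1.** *For any estimators $\hat f_1,\dots,\hat f_K$ and any $0<\delta\le1$, there is an estimator $\tilde f$ such that, for all $\eta$,*
$$\mathbb E R(\tilde f)\le\min_{1\le j\le K}\mathbb E_\delta R(\hat f_j)+\frac{8\sigma^2\log K}{n\delta}. \tag{2.1}$$

*Proof.* We use the randomization of Nemirovski (2000); see also Oliveira, Lei and Tibshirani (2021). Let $W$ be an independent standard Gaussian vector. The vectors $Y'=Y+\sigma\sqrt\delta\,W$ and $Y''=Y-\sigma W/\sqrt\delta$ are independent, with mean $\eta$ and noise variances $(1+\delta)\sigma^2$ and $(1+1/\delta)\sigma^2$.

For $K$ deterministic functions and noise variance $v$, exponential weighting satisfies (1.2) with $C=1$ and $\Delta=4v(\log K)/n$ [Dalalyan and Tsybakov, 2008; Rigollet and Tsybakov, 2012, (3.4)]. Apply this to the functions $\hat f_j(Y')$ and the data $Y''$, conditionally on $Y'$. Averaging the resulting estimator over $W$ can only reduce its risk. ∎

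For a convex class, multiplying the noise variance by $1+\delta$ multiplies the minimax risk by at most $1+\delta$. Hence (1.3) holds for convex classes with $C=2$ and $\Delta=8\sigma^2(\log K)/n$. The question is whether such regularity in the noise level is needed.

### 2.2 A First Obstruction

**Proposition 2.2.** *For large $n$, there are two classes, each with minimax risk at most $5\sigma^2/n$, whose union has minimax risk at least $c(\log n)^{1/4}\sigma^2/n$, where $c>0$ is an absolute constant.*

*Proof.* Let $a\ge1$ solve $ne^{-a^2/2}=a^{-1/2}$, so that $a\sim\sqrt{2\log n}$. Split $\{-a\sigma,a\sigma\}^n$ according to the parity of the number of minus signs. Let $\Phi$ be the standard normal distribution function. By the union bound and $\Phi(-y)\le e^{-y^2/2}/y$, least squares over either class has risk at most
$$\frac{\sigma^2}{n}\sum_{w\ge2}\binom nw4a^2w\,\Phi(-a\sqrt w)\le\frac{4\sigma^2}{n}\sum_{w\ge2}\frac{\sqrt w\,a^{1-w/2}}{w!}\le\frac{5\sigma^2}{n}.$$
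Under the uniform prior on the union, each coordinate of the posterior mean has the wrong sign with probability $\Phi(-a)$. The Bayes risk is therefore at least $\sigma^2a^2\Phi(-a)\ge\sigma^2\sqrt a/(6n)$. ∎

A logarithmic factor in $\Delta$ would account for this example. We now show that logarithmic factors do not suffice in general.

## 3. Lower Bounds

In this section, $c>0$ is an absolute constant and $n$ exceeds an absolute constant. All classes are finite and consist of functions bounded by $10\sigma$.

### 3.1 Aggregation without Splitting

**Theorem 3.1.** *There are at most $n$ classes $\mathcal F_j$ such that*
$$\mathcal R\Big(\bigcup_j\mathcal F_j\Big)\ge e^{c\sqrt{\log n}}\Big(\max_j\mathcal R(\mathcal F_j)+\frac{\sigma^2}{n}\Big).$$

Thus, if (1.2) holds for every family of $n$ estimators, then $C$ or $n\Delta/\sigma^2$ is at least $e^{c\sqrt{\log n}}$. This quantity grows faster than every power of $\log n$.

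The gap is wider for larger families. Assume that
$$(\log n)^{20}\le\log K\le\sqrt n,\qquad\text{and set}\quad\Gamma=\exp\big(c\sqrt{\log n\,\log\log K}\big). \tag{3.1}$$

**Theorem 3.2.** *Under (3.1), there are at most $K$ classes $\mathcal F_j$ such that*
$$\max_j\mathcal R(\mathcal F_j)\le\frac{\sigma^2}{n}\qquad\text{and}\qquad\mathcal R\Big(\bigcup_j\mathcal F_j\Big)\ge\Gamma\,\frac{\sigma^2\log K}{n}.$$

Suppose that $\log K=n^\alpha$, as happens when the estimators are indexed by sparsity patterns of polynomial size. Then $\Gamma=n^{c\sqrt\alpha}$. Since $\sqrt\alpha\gg\alpha$ for small $\alpha$, no remainder of the form $\sigma^2(\log K)^p\,n^{-1+o(1)}$ is possible in (1.2), for any fixed $p$ and $C$.

### 3.2 Optimality of Splitting

Define the optimal remainder with noise inflation $\delta$ and leading constant $C$ by
$$\Delta^*_{n,K}(\delta,C)=\sup_{\hat f_1,\dots,\hat f_K}\ \inf_{\tilde f}\ \sup_\eta\Big\{\mathbb E R(\tilde f)-C\min_{1\le j\le K}\mathbb E_\delta R(\hat f_j)\Big\}.$$

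**Theorem 3.3.** *Under (3.1), for all $1/\Gamma\le\delta\le1$ and all $1\le C\le n$,*
$$\frac{\sigma^2\log K}{9n\delta}\le\Delta^*_{n,K}(\delta,C)\le\frac{8\sigma^2\log K}{n\delta}.$$

The upper bound is (2.1). In this range, sample splitting followed by exponential weighting is therefore rate optimal. Its remainder cannot be improved even by allowing the leading constant to be as large as $n$.

## 4. Hierarchical Hashing

### 4.1 Sources

A *source* of dimension $d$ is a random matrix $S$ over $\mathbb F_2$ with $d$ columns and possibly no rows. Let $b$ be uniform on $\mathbb F_2^d$ and $Z\sim\mathcal N(0,I_d)$, with $S,b,Z$ independent. Put $\theta_i=(-1)^{b_i}$ and
$$Y_s=\sqrt s\,\theta+Z,\qquad s\ge0 .$$
Let $p_s$ be the posterior distribution of $b$ given $(Y_s,S,Sb)$. For $0<\lambda<1$, define
$$D_s=-\log p_s(b),\qquad H(s)=\mathbb E D_s,\qquad u(s,\lambda)=\mathbb E e^{\lambda D_s}-1,$$
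and
$$m(s)=\mathbb E\big|\theta-\mathbb E[\theta\mid Y_s,S,Sb]\big|_2^2 .$$
Thus $H$ is the posterior entropy and $m$ is the Bayes risk.

We use two operations on sources.

* The *product of $N$ copies* is the block diagonal matrix whose blocks are $N$ independent copies of $S$. Its variable $D_s$ is a sum of $N$ independent copies of the original one.
* A *hash of length $\rho=r\log2$* appends to $S$ an independent uniform matrix $B$ with $r\ge0$ rows. We write $D_s',H',u',m'$ for the quantities of the new source.

**Lemma 4.1.** *Every source has the following properties.*

(a) *The function $m$ is nonincreasing, $m(s)\le\min\{d,4dH(s)\}$, and*
$$H(s)-H(t)=\frac12\int_s^tm(z)\,dz. \tag{4.1}$$

(b) *The function $u(s,\lambda)$ is nonincreasing in $s$. The function $u(s,\lambda)/\lambda$ is nondecreasing and log-convex in $\lambda$, and is at least $H(s)$.*

(c) *After a hash of length $\rho$, we have $H'(s)\ge H(s)-\rho$ and, for $y\ge 0$,*
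$$u'(s,\lambda)\le e^{-\lambda\rho}\,\mathbb E e^{\lambda D_s},\qquad\mathbb P(D_s-D_s'>\rho+y)\le e^{-y}. \tag{4.2}$$

*Proof.* (a) For a square integrable vector $\theta$, the derivative in $s$ of the mutual information between $\theta$ and $\sqrt s\,\theta+Z$ is half the minimum mean squared error (Guo, Shamai and Verdú, 2005, Theorem 2). Applied conditionally on $(S,Sb)$, this gives (4.1). For $s<t$, one can generate $Y_s$ from $Y_t$ by rescaling and adding noise, so $m$ is nonincreasing. The estimator $0$ gives $m\le d$. A draw from $p_s$ differs from $b$ with probability $\mathbb E(1-e^{-D_s})\le H(s)$, and its loss is at most $4d$.

(b) We have $1+u(s,\lambda)=\mathbb E\sum_{b'}p_s(b')^{1-\lambda}$. The sum is a concave function of the posterior, so monotonicity in $s$ follows from Jensen's inequality. The other claims follow from
$$u(s,\lambda)/\lambda=\int_0^\infty e^{\lambda y}\,\mathbb P(D_s>y)\,dy .$$

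(c) Let $q=\sum_{b':Bb'=Bb}p_s(b')$, so that $e^{D_s'}=q\,e^{D_s}$. Each $b'\ne b$ satisfies $Bb'=Bb$ with probability $e^{-\rho}$. The average of $e^{D_s'}$ over $B$ is thus at most $1+e^{D_s-\rho}$. Jensen's inequality and $(1+y)^\lambda\le1+y^\lambda$ give the first bound in (4.2).

Given $(Y_s,S,Sb,B)$, the vector $Bb$ takes at most $e^\rho$ values, and $q$ is the conditional probability of the value taken. Hence $\mathbb E\log(1/q)\le\rho$ and $\mathbb P(q<e^{-\rho-y})\le e^{-y}$. Since $D_s-D_s'=\log(1/q)$, the remaining claims follow. ∎

### 4.2 Sources with an Abrupt Transition

By (4.1), the Bayes risk is large somewhere if $H$ falls over a short interval. By (4.2), a short hash removes almost all the uncertainty if $D_s$ has a moderate exponential moment. The next proposition provides both properties at once. The classes $\mathcal F_j$ will be indexed by the values of one additional hash.

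Throughout, $T=10^9$ and $A=10^{12}$. We make no attempt to optimize constants.

**Proposition 4.1.** *There is an absolute constant $C_0\ge1$ with the following property. Let $L\ge8$ be an integer, let $1/(2L)\le\varepsilon\le1/8$, and put $\lambda=\varepsilon(1+2\varepsilon)^{-L}/(2T)$. Then there exist a source of dimension at most $e^{C_0L/\varepsilon}$ and numbers $1\le s<t\le100$ such that*
$$t-s\le100\cdot2^{-L},\qquad\mathbb E e^{\lambda D_s}\le\frac{C_0}{\varepsilon},\qquad H(s)-H(t)\ge\frac{\varepsilon^3}{C_0\lambda}. \tag{4.3}$$

*Proof.* See the Appendix. ∎

The construction alternates products and hashes. A product followed by a hash replaces $u$ by at most $e^{-\lambda\rho}(1+u)^N$. When $Nu$ is a large constant, this map amplifies relative changes in $u$, so the interval $[s,t]$ can be halved at each of $L$ levels.

The difficulty is to keep the first bound in (4.2) tight up to a constant that does not deteriorate with the level. We achieve this by dividing $\lambda$ by $1+2\varepsilon$ at each level, at the cost of a factor $e^{O(1/\varepsilon)}$ in the dimension. Balancing these two losses produces the square root in the exponents of Section 3.

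Several ingredients are classical. Random hashing goes back to Slepian and Wolf (1973), fractional moment bounds to Gallager (1965), and layered codes to Forney (1966). Sharpening a threshold by iteration is the method of Valiant (1984). Our recursion, which sums independent copies and subtracts a constant, resembles the hierarchical model of Derrida and Retaux (2014).

## 5. Related Problems

*Other costs of adaptation.* For estimation at a point, adaptation is known to cost a logarithmic factor (Lepski, 1990; Brown and Low, 1996). That phenomenon occurs for convex classes. The obstruction found here concerns the global squared loss and, by Proposition 2.1, cannot occur for convex classes. Our classes are designed for a given noise level. They show that a logarithmic oracle inequality for nonlinear estimators needs a restriction on the estimators or an inflation of the noise.

*The exact price.* We do not know whether the exponent $\sqrt{\log n}$ in Theorem 3.1 is optimal. In particular, it is open whether $n$ arbitrary estimators can always be aggregated with a fixed leading constant and remainder $\sigma^2n^{-1+o(1)}$.

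## Appendix

### Choice of the Hash Length

**Lemma A.1.** *Let $0<\varepsilon\le1/8$, $0<\lambda\le\varepsilon/(2T)$, $a\ge1$ and $1\le h\le1/\varepsilon$. Suppose that a source satisfies*
$$\gamma:=\log\mathbb E e^{\lambda D_s}\ge a+4,\qquad\log\mathbb E e^{(1+\varepsilon)\lambda D_s}\le aT .$$
*Then there is a hash length $\rho$ such that $U':=e^{\gamma-\lambda\rho}$ belongs to $[e^{-aT/\varepsilon},e^{a+5}]$ and the following holds. For some event $\Omega$ and some random variable $X'$,*
$$2\le X'\le\min\{\lambda D_s',\,h+3\}\ \text{ on }\Omega,\qquad\mathbb E[e^{X'}\mathbf 1_\Omega]\ge\frac{\varepsilon h}{8aT}\,e^{-a}U' .$$

*Proof.* Put $X=\lambda D_s$ and $M=aT/\varepsilon$. Then
$$\mathbb E[e^X\mathbf 1_{X>M}]\le e^{-\varepsilon M+aT}=1,\qquad\mathbb E[e^X\mathbf 1_{X<\gamma-2}]\le e^{\gamma-2}.$$
The event $\{\gamma-2\le X\le M\}$ therefore contributes at least $e^\gamma/2$ to $\mathbb Ee^X$. Cover $[\gamma-2,M]$ by at most $2M/h$ intervals of length $h$. For some $x\in[\gamma-2,M]$, the event $\Omega_0=\{x\le X\le\min(x+h,M)\}$ satisfies
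$$\mathbb E[e^X\mathbf 1_{\Omega_0}]\ge\frac{he^\gamma}{4M}.$$

Let $\rho$ be the largest multiple of $\log2$ with $\lambda\rho\le x-a-2$. It is nonnegative because $x\ge a+2$. Moreover $x-a-3\le\lambda\rho\le M$, which gives the bounds on $U'$. Define
$$X'=X-\lambda\rho-a,\qquad\Omega=\Omega_0\cap\{D_s-D_s'\le\rho+2M\}.$$
On $\Omega$ we have $2\le X'\le h+3$. We also have $\lambda D_s'\ge X'$ there, since $2\lambda M\le a$. Finally, by (4.2),
$$\mathbb E[e^X\mathbf 1_{\Omega_0\setminus\Omega}]\le e^Me^{-2M}\le\frac1M\le\frac{he^\gamma}{8M}.$$
Thus $\mathbb E[e^X\mathbf 1_\Omega]\ge he^\gamma/(8M)$. Multiplying by $e^{-\lambda\rho-a}$ completes the proof. ∎

### Proof of Proposition 4.1

Put $\lambda_l=\varepsilon(1+2\varepsilon)^{-l}/(2T)$. For $l=0,\dots,L$, we construct a source of dimension at most $e^{2Tl/\varepsilon}$, an interval $[s,t]\subset[1,100]$ of length $99\cdot2^{-l}$, and a number $U\in[e^{-T/\varepsilon},e^6]$. With $\lambda=\lambda_l$, they will satisfy
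$$u\big(s,(1+2\varepsilon)\lambda\big)\le U,\qquad u(s,\lambda)\ge U/A,\qquad u(t,\lambda)\le e^{-50}U. \tag{A.1}$$

*Initial source.* Take $d=1$ and no rows. Then $e^{D_z}=1+Q$, where $Q$ is the likelihood ratio of the wrong sign to the true sign, and $\mathbb E\sqrt Q=e^{-z/2}$. Hence $u(z,1/2)\le e^{-z/2}$. By Lemma 4.1(b), $u(z,\lambda)\le2\lambda e^{-z/2}$ for $\lambda\le1/2$. By (4.1), $H(1)\ge\log2-1/2$. Therefore (A.1) holds with $[s,t]=[1,100]$ and $U=2\lambda_0$.

*Products.* Assume (A.1), and put $g=\log(1+u(s,\lambda))$ and $N=\lceil200/g\rceil$. Since $U/(2A)\le g\le7$,
$$200\le Ng\le207,\qquad N\le1+400Ae^{T/\varepsilon}\le e^{2T/\varepsilon}.$$
Since $e^{50}\ge4A$, we have $\log(1+u(t,\lambda))\le g/2$. Log-convexity gives
$$u\big(s,(1+\varepsilon)\lambda\big)\le2\sqrt A\,u(s,\lambda),$$
and hence $\log\big(1+u(s,(1+\varepsilon)\lambda)\big)\le2\sqrt A\,g$. For the product of $N$ copies, write $G(z,\lambda)=\log\mathbb Ee^{\lambda D_z}$. We have shown that
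$$G(s,\lambda)\ge200,\qquad G(t,\lambda)\le G(s,\lambda)-100,\qquad G\big(s,(1+\varepsilon)\lambda\big)\le T. \tag{A.2}$$

*Inductive step.* On one of the two halves of $[s,t]$, say $[s',t']$, the function $G(\cdot,\lambda)$ decreases by at least $50$. In particular, $\gamma=G(s',\lambda)\ge50$. By monotonicity, $G(s',(1+\varepsilon)\lambda)\le T$.

Apply Lemma A.1 to the product at $s'$, with $a=1$ and $h=1/\varepsilon$. It gives a hash and a number $U'\in[e^{-T/\varepsilon},e^6]$. Put $\lambda'=\lambda/(1+2\varepsilon)=\lambda_{l+1}$. By (4.2),
$$u'(s',\lambda)\le U',\qquad u'(t',\lambda')\le u'(t',\lambda)\le e^{-50}U'.$$
On $\Omega$, since $2\le X'\le1/\varepsilon+3$,
$$\lambda'D'_{s'}\ge\frac{X'}{1+2\varepsilon}\ge\max\{1,X'-3\}.$$
Using $e^y-1\ge e^y/2$ for $y\ge1$, we get
$$u'(s',\lambda')\ge\frac{e^{-3}}2\,\mathbb E[e^{X'}\mathbf 1_\Omega]\ge\frac{U'}{16e^4T}\ge\frac{U'}A .$$
This is (A.1) at level $l+1$.

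*From moments to entropy.* Consider level $L$, with $\lambda=\lambda_L$, and put $a=\lceil\log(1/\varepsilon)\rceil\le L$. Take $aN$ copies instead of $N$, so that the bounds $200$, $100$ and $T$ in (A.2) are multiplied by $a$. Apply Lemma A.1 at $s$, with this $a$ and with $h=1$. Then
$$\lambda H'(s)\ge2\,\mathbb P(\Omega)\ge2e^{-4}\frac{\varepsilon}{8aT}e^{-a}U'\ge\frac{e^{-3a}U'}A .$$
On the other hand, Lemma 4.1 gives
$$\lambda H'(t)\le e^{-100a}U'\le\frac{e^{-3a}U'}{2A},\qquad u'(s,\lambda)\le U'.$$

Finally, take the product of $\lceil1/U'\rceil$ copies of this source. It satisfies
$$H(s)-H(t)\ge\frac{e^{-3a}}{2A\lambda},\qquad\mathbb Ee^{\lambda D_s}\le e(1+U')\le e^{a+7}.$$
Its dimension is at most $2a\,e^{2T(L+1)/\varepsilon+aT/\varepsilon}$. Since $e^a\le e/\varepsilon$ and $a\le L$, the proposition follows. ∎

### From Sources to Classes

Consider a source $S$ of dimension at most $n$, a hash $B$, and $x\in[1,100]$. For fixed values of $S$ and $B$, let $m_S(x)$ and $m_{S,B}(x)$ be the conditional Bayes risks without and with the hash. Their averages over $(S,B)$ are the Bayes risks of the two sources. Define
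$$\mathcal F_j=\{\sigma\sqrt x\,\theta:\ Sb=0,\ Bb=j\},$$
where vectors are padded with zeros to length $n$ and empty classes are discarded.

Coordinate sign changes preserve the noise distribution and the loss. They map the cosets of a binary linear code onto each other, so the conditional risks do not depend on the values of $Sb$ and $Bb$. Sign changes also act transitively on each $\mathcal F_j$ and on their union. The posterior means for the uniform priors therefore have constant risk and are minimax. Consequently,
$$\mathcal R\Big(\bigcup_j\mathcal F_j\Big)=\frac{\sigma^2x}{n}\,m_S(x),\qquad\mathcal R(\mathcal F_j)=\frac{\sigma^2x}{n}\,m_{S,B}(x). \tag{A.3}$$

### Proof of Theorem 3.1

Apply Proposition 4.1 with $L=\lfloor c_0\sqrt{\log n}\rfloor$ and $\varepsilon=1/L$. Then $\lambda\ge1/(2e^2TL)$. Add a hash with $r=\lceil L/(\lambda\log2)\rceil=O(L^2)$ rows. For a small enough absolute constant $c_0$, both the dimension and $2^r$ are at most $n$.

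For large $n$, Lemma 4.1 and (4.3) give $H'(s)\le e^{-L}C_0L/\lambda\le2^{-L}$. By (4.1),
$$\int_s^t\big(1+m'(z)\big)\,dz\le102\cdot2^{-L},\qquad\int_s^tm(z)\,dz\ge\frac1{C_0L^3}.$$
For large $n$, there are therefore a point $x\in[s,t]$ and values of $S,B$ such that
$$m_S(x)\ge2^{L/2}\big(1+m_{S,B}(x)\big).$$
The result follows from (A.3) and $x\ge1$. ∎

### Proofs of Theorems 3.2 and 3.3

All inequalities below are for large $n$. Put $\Lambda=\log n$ and $\ell=\log\log K$. Apply Proposition 4.1 with
$$L=\lfloor c_0\sqrt{\Lambda\ell}\rfloor,\qquad\varepsilon=\min\{1/8,\ \ell/(4L)\},\qquad c_0=1/(32C_0).$$
Then $L/\varepsilon\le8c_0\Lambda$, so the dimension $d$ is at most $n^{1/4}$. Also $1/\varepsilon\le\sqrt\Lambda$ and $(1+2\varepsilon)^L\le\sqrt{\log K}$. By (3.1) and (4.3),
$$\lambda\log K\ge\Lambda^9,\qquad\mathbb Ee^{\lambda D_s}\le\Lambda,\qquad\Lambda^{-2}\le\lambda\big(H(s)-H(t)\big)\le\lambda H(s)\le\Lambda . \tag{A.4}$$
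We take $c\le c_0/2$ in (3.1), so that $\Gamma\le2^L/9$.

*Step 1: an interval on which $m$ is large and nearly constant.* Since $m$ is nonincreasing and $m\le n$,
$$\int_s^tm(z)\,dz\le\frac1n+\sum_yy\,m(s+y).$$
Here $y$ runs over the numbers $2^in^{-2}\le t-s$ with $i\ge0$, of which there are at most $3\Lambda$. By (4.1) and (A.4), one such $y$ satisfies $\lambda y\,m(s+y)\ge1/(3\Lambda^3)$. By (4.1) again,
$$\lambda y\,m(s+y/2)\le4\lambda H(s)\le4\Lambda .$$
Thus $m$ decreases by a factor of at most $12\Lambda^4\le2^{\lceil\Lambda\rceil}$ on $[s+y/2,s+y]$.

Divide this interval into $\lceil\Lambda\rceil$ equal parts. On one part, say $[x-\tau,x+\tau]$, the function $m$ decreases by a factor of at most $2$. With $v=\tau\,m(x+\tau)$, we obtain
$$\tau\le2^{-L},\qquad m(x-\tau)\le2m(x+\tau),\qquad\Lambda^{-5}\le\lambda v\le\Lambda . \tag{A.5}$$

*Step 2: a product and two hashes.* Take $N=\lfloor(\log K)/(3v)\rfloor$ copies and put $V=Nv$. By (A.4) and (A.5),
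$$\tfrac14\log K\le V\le\tfrac13\log K,\qquad N\le\Lambda^5\lambda V,\qquad Nd\le n .$$
Let $H_N=NH$ be the entropy of the product. By (4.1) and (A.5),
$$H_N(x)-H_N(x+\tau)\ge V/2,\qquad H_N(x-\tau)-H_N(x+\tau)\le2V. \tag{A.6}$$

We claim that, for every $z\ge s$, a hash of the product of length at least $H_N(z)+V/8$ leaves entropy at most $n^{-4}$ at $z$. To see this, put $\kappa=\Lambda^{-7}$. For $X\ge0$ we have $e^{\kappa X}\le1+\kappa X+2\kappa^2e^X$. Apply this to each copy with $X=\lambda D_z$, and use (A.4) and Lemma 4.1(b). For the product, this gives
$$\log\mathbb Ee^{\kappa\lambda D_z}\le\kappa\lambda H_N(z)+2\kappa^2\Lambda N\le\kappa\lambda\big(H_N(z)+V/16\big).$$
By Lemma 4.1(b) and (c), the entropy after the hash is at most
$$(\kappa\lambda)^{-1}e^{-\kappa\lambda V/16}\le ne^{-\Lambda^2/64}\le n^{-4},$$
which proves the claim.

Now apply a first hash whose length $\rho$ satisfies $0\le\rho-H_N(x+\tau)-V/8\le1$. Call the resulting source $S$, with entropy $H_1$ and Bayes risk $m_1$. The claim gives $H_1(x+\tau)\le n^{-4}$. Lemma 4.1(c) and (A.6) give $H_1(x)\ge3V/8-1$. Hence
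$$m_1(x)\ge\frac2\tau\big(H_1(x)-H_1(x+\tau)\big)\ge\frac V{2\tau}\ge\frac{\log K}{8\tau}. \tag{A.7}$$

Apply a second hash $B$ with $\lfloor\log_2K\rfloor$ rows, and let $m_2$ be the new Bayes risk. The length of $B$ is at least $2V$. By (A.6), the two hashes have total length at least $H_N(x-\tau)+V/8$. The claim and Lemma 4.1(a) give
$$m_2(x)\le m_2(x-\tau)\le4n^{-3}. \tag{A.8}$$

*Step 3: proof of Theorem 3.2.* By (A.7) and (A.8), there are values of $S,B$ for which
$$m_S(x)-n^2m_{S,B}(x)\ge\frac{\log K}{9\tau}\ge\Gamma\log K .$$
Since $m_S(x)\le n$, these values also satisfy $m_{S,B}(x)\le1/n$. The theorem follows from (A.3) and $1\le x\le100$.

*Step 4: the lower bound in Theorem 3.3.* Put $w=\tau(1+\delta)/\delta$. Since $\delta\ge1/\Gamma\ge2\tau$, we have $w\le1\le x$. Let $\eta=\sigma\sqrt w\,\theta$, padded with zeros. Introduce an auxiliary observation $Y^0=\sqrt{x-w}\,\theta+Z^0$, where $Z^0$ is an independent standard Gaussian vector.

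Together with $Y^0$, the data (1.1) are equivalent to $Y_x$. At noise variance $(1+\delta)\sigma^2$, they are equivalent to $Y_{x-\tau}$, because $w/(1+\delta)=w-\tau$.

Fix a value of $(S,Sb,B,Y^0)$, and use the conditional law of $\eta$ as a prior. Let $\hat f_j$ be the posterior mean at noise variance $(1+\delta)\sigma^2$ under this prior further conditioned on $Bb=j$. This defines at most $K$ estimators. For every $\tilde f$, the supremum over $\eta$ in the definition of $\Delta^*_{n,K}(\delta,C)$ is at least the Bayes risk at noise variance $\sigma^2$, minus $C$ times the prior average of $\mathbb E_\delta R(\hat f_{Bb})$.

Average this bound over $(S,Sb,B,Y^0)$. By (A.7), (A.8) and $C\le n$,
$$\Delta^*_{n,K}(\delta,C)\ge\frac{\sigma^2w}{n}\big(m_1(x)-C\,m_2(x-\tau)\big)\ge\frac{\sigma^2\log K}{9n\delta}. \qquad∎$$
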